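\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[divide={2.45cm,*,2.45cm}]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\End}{\textnormal{End}}
\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\Ind}{\textnormal{Ind}}
\newcommand{\cind}{\textnormal{c-ind}}
\newcommand{\GL}{\textnormal{GL}}
\newcommand{\PGL}{\textnormal{PGL}}
\newcommand{\nH}{\textnormal{H}}
\newcommand{\pr}{\textnormal{pr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
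\newcommand{\opl}{\mathsf{l}}
\newcommand{\opr}{\mathsf{r}}
\newcommand{\step}[1]{\vspace{5pt}\textit{Step #1.}}

\begin{document}

\title{Undecidability for finitely presented mod $p$ representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a nonarchimedean local field of residual characteristic $p$, and let $G=\GL_n(F)$, with $n\geq 4$ if $F\neq\bbQ_p$ and $n\geq 6$ if $F=\bbQ_p$. We encode every finitely presented algebra over a finite field of characteristic $p$ in a finitely presented smooth representation of $G$. It follows that no algorithm can decide whether such a representation is zero, irreducible, or admissible. We also obtain a nonzero finitely presented representation which is killed by every additive functor to finitely generated pro-$p$-Iwahori--Hecke modules, and by every additive functor to coherent complexes on the Emerton--Gee stack. The results hold for all $p$, and for most split groups with connected center.
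\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a nonarchimedean local field of residual characteristic $p$, let $G$ be the group of $F$-points of a split connected reductive group, and let $k$ be a finite field of characteristic $p$. There are two main proposals for describing smooth $k$-representations of $G$ by noetherian objects. The first passes to modules over the pro-$p$-Iwahori--Hecke algebra $\cH$, which is a finite module over its finitely generated center \cite{Vi}. The second, for $G=\GL_n(F)$ with $F$ of characteristic $0$, is the categorical $p$-adic Langlands conjecture of Emerton--Gee--Hellmann \cite[\S 6.1]{EGH}. It asks for a fully faithful functor
\begin{equation}\label{EGH}
D^b_{\textnormal{f.p.}}(G)\longrightarrow D^b_{\textnormal{coh}}(\cX_n)
\end{equation}
from complexes with finitely presented cohomology to coherent complexes on the Emerton--Gee stack.

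For $\GL_2(\bbQ_p)$, both proposals succeed under mild hypotheses (\cite{Ol}, \cite{DEG}). Kozio\l\ \cite{Ko} proved that for $F\neq\bbQ_p$ and $p>7$, taking pro-$p$-Iwahori invariants is not an equivalence unless $G$ is a torus. His obstruction is an irreducible non-admissible representation, built from those of \cite{GLS}, \cite{LS} and \cite{Hu}. These arise from infinite constructions, so one may hope that the difficulty disappears for finitely presented representations. There is evidence for this when $G=\GL_2(F)$ and $F$ is a proper extension of $\bbQ_p$: finitely presented representations form an abelian category \cite{Sh}, and no irreducible supersingular representation belongs to it (\cite{Sc}, \cite{Wu}).

We show that in higher rank, finitely presented representations are as complicated as finitely presented algebras. Our hypotheses, stated in Section \ref{sec:recoll}, cover $\GL_n(F)$ for $n\geq4$ when $F\neq\bbQ_p$, and $\GL_n(\bbQ_p)$ for $n\geq 6$, with no condition on $p$. To each finitely presented $k$-algebra $S$ we attach an explicit finitely presented representation of $G$. It contains a copy of $S$, it vanishes exactly when $S$ does, and the center of $S$ acts on it (Theorem \ref{mainthm}). Consequently the word problem for finitely presented representations is unsolvable, and no algorithm can tell whether one of them is zero, irreducible, or admissible (Theorem \ref{thm:undec}). Moreover, one nonzero finitely presented representation is killed by \emph{every} additive functor to finitely generated $\cH$-modules or to $D^b_{\textnormal{coh}}(\cX_n)$ (Corollary \ref{cor:functors}). In particular, for these $n$ a functor \eqref{EGH} cannot even be faithful. Remark \ref{rmk:limits} describes what is left open.

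The proof has two parts. We first find a compact induction $C$, of $\PGL_2(F)$ for $F\neq\bbQ_p$ or of $\PGL_3(\bbQ_p)$, whose quotients contain arbitrarily many independent copies of $C$. It is known that quotients of compact inductions can have many unexpected invariant vectors (\cite{Sc}, \cite{Wu}, \cite{FLLMR}). We detect the copies of $C$ with a variant of Emerton's derived ordinary parts \cite{Em}, computed on principal series as in Hauseux \cite{Ha}. We then use two commuting copies of the group to simulate left and right multiplication in a free algebra. This idea is modeled on Mihailova's fiber products of free groups \cite{Mi}.

\section{Notation and recollections}
\label{sec:recoll}

Write $\cO_F$ for the ring of integers of $F$, $\varpi$ for a uniformizer, and $k_F$ for the residue field, of order $q$. The finite field $k$ is assumed to contain $k_F$. All representations are smooth and defined over $k$.

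Let $\bG$ be a split connected reductive group with connected center, identified with its Chevalley model. Put $G=\bG(F)$, and let $K_m$ be the $m$-th congruence subgroup of $\bG(\cO_F)$. One of the following is in force throughout.
\begin{enumerate}[label=(\Alph*), ref=\Alph*]
\item $F\neq\bbQ_p$, and the Dynkin diagram of $\bG$ has two distinct non-adjacent nodes. We put $d=2$. \label{caseA}
\item $F=\bbQ_p$, and the Dynkin diagram of $\bG$ has an induced subdiagram of type $\textnormal{A}_2\times\textnormal{A}_2$. We put $d=3$. \label{caseB}
\end{enumerate}
In case \eqref{caseA}, $F$ may have characteristic $p$. Let $P=MU$ be the standard parabolic subgroup attached to the chosen nodes, and put
$$G_1:=\PGL_d(F),\qquad H:=G_1\times G_1.$$
The center of $M$ is a split torus. Hence $M$ surjects onto $H$, with compactly generated kernel.

A representation is \emph{finitely presented} if it is the cokernel of a map between representations compactly induced from finite-dimensional representations of compact open subgroups. This property passes to quotients by finitely generated subrepresentations, and is preserved by inflation from $H$ to $M$. Fix a global field $F_0$ having $F$ as a completion, so that $\bG(F_0)$ is dense in $G$. By a \emph{presentation} we mean integers $m,n\geq1$ and a finite subset of $k[\bG(F_0)]^n$. It presents the quotient of $k[G/K_m]^n$ by the subrepresentation which the subset generates. Every finitely presented representation of $G$ has a presentation. A presentation is a finite string of symbols, so it can be the input of an algorithm.

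We next recall some facts about $G_1$. Let $B=TN$ be the upper triangular Borel subgroup, $\overline B=T\overline N$ its opposite, and $K=\PGL_d(\cO_F)$. A subscript $0$ on $B$, $T$, $N$ denotes intersection with $K$, and a subscript $1$ on $T$, $N$ denotes intersection with the first congruence subgroup. Let $I_1$ be the upper triangular pro-$p$-Iwahori subgroup. Let $\Lambda\subset T$ be the lattice of cocharacters evaluated at $\varpi$. Put $R=k[\Lambda]$, and let $L$ be its fraction field.

The letters $\chi,\psi$ denote characters $T_0/T_1\to k^\times$. Given $\chi$, choose a weight $\lambda$ of $\GL_d$ which induces $\chi$ and satisfies $1\leq\langle\lambda,\alpha^\vee\rangle\leq q-1$ for all simple roots $\alpha$. Let $\sigma_\chi$ be the irreducible representation of $K$ of highest weight $\lambda$. Thus $\sigma_\chi^{N_0}=\chi$, and $\sigma_1$ is the Steinberg representation. Put
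$$C_\chi:=\cind_K^{G_1}(\sigma_\chi),\qquad \Pi_\chi:=\Ind_{\overline B}^{G_1}(L_\chi),$$
where $L_\chi$ is the field $L$, with $\Lambda$ acting by multiplication and $T_0$ acting by $\chi$. We use two known results.
\begin{itemize}[label=$\diamond$]
\item Suppose $v'$ is a vector in a representation of $\PGL_d(k_F)$, fixed by $\overline N(k_F)$, on which the torus acts by $\chi$. Then $\sum_{u\in N(k_F)}uv'$ is zero or generates a copy of $\sigma_\chi$ (Carter--Lusztig \cite{CL}).
\item There is an embedding $C_\chi\hookrightarrow\Pi_\chi$. Its image is stable under a subring $R^+\subset R$ with fraction field $L$, and $\Pi_\chi$ is the directed union of the $r^{-1}C_\chi$ for $0\neq r\in R^+$ (\cite[Thm. 1.2]{HV}; see also \cite[Thm. 3.1]{He2}).
\end{itemize}

\section{Self-similar compact inductions}

In this section we work with $G_1$. Our aim is to find a character $\chi$ such that a quotient of $C_\chi$ contains $C_\chi\oplus C_\chi$.

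For a representation $V$ of a closed subgroup $N'$ of $N$, let $\nH^i_c(N',V)$ be the direct limit, under corestriction, of the groups $\nH^i(N'',V)$ as $N''$ grows through the compact open subgroups of $N'$. Shapiro's lemma gives
\begin{equation}\label{shapiro}
\nH^i_c(N,\cind_{N'}^N(V))\cong\nH^i_c(N',V).
\end{equation}
If $V$ is a representation of $B$, then $T$ acts smoothly on $\nH^i_c(N,V)$, and we set
$$\Omega^i(V):=L\otimes_R\nH^i_c(N,V),\qquad \Omega:=\Omega^0.$$
These are $L$-vector spaces with a smooth action of $T_0$. The functors $\Omega^i$ commute with direct limits and give long exact sequences. The irreducible smooth $L$-representations of $T_0$ are the characters $\chi$, so we may speak of the characters occurring in $\Omega^i(V)$, counted with multiplicity.

\begin{lemma}\label{lem:omega}
\begin{enumerate}
\item We have $\Omega^i(C_\chi)\cong L\otimes_k\nH^i(N_0,\sigma_\chi)$. In particular, $\Omega(C_\chi)$ is the line $\chi$.
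\item Let $X$ be a direct sum of representations of the form $C_\chi$. Every nonzero subrepresentation $Y$ of $X$ has $\Omega(Y)\neq0$. Hence a $G_1$-map out of $X$ is injective if it is injective on $\Omega(X)$.
\item Let $V$ be a representation of $G_1$. Every line in $\Omega(V)$ on which $T_0$ acts by $\chi$ is the image of $\Omega(C_\chi)$ under an embedding $C_\chi\hookrightarrow V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Iwasawa decomposition gives
$$C_\chi|_B=\cind_{B_0}^B(\sigma_\chi)=\bigoplus_{\lambda\in\Lambda}\lambda\cdot\cind_{N_0}^N(\sigma_\chi).$$
So $\nH^i_c(N,C_\chi)=R\otimes_k\nH^i(N_0,\sigma_\chi)$ by \eqref{shapiro}.

(2) As a representation of $N$, the space $X$ is a sum of compact inductions from compact open subgroups. A nonzero $y\in Y$ has finitely many nonzero components, all supported on some compact open subgroup $N''$. As $N''$ is pro-$p$, the $N''$-span of $y$ contains a nonzero $N''$-fixed vector. Its trace to any larger subgroup is a sum of translates with disjoint supports, and so is nonzero. Thus $\nH^0_c(N,Y)$ is a nonzero submodule of the free $R$-module $\nH^0_c(N,X)$.

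(3) After multiplying a generator of the line by a nonzero element of $R$, we may assume that it comes from a $\chi$-eigenvector in $\nH^0_c(N,V)$. This class is represented by a $\chi$-eigenvector $v\in V^{\lambda N_0\lambda^{-1}}$ for some $\lambda\in\Lambda$. Replacing $v$ by $\lambda^{-1}v$, we may assume $v\in V^{N_0}$.

Choose $z\in\Lambda$ with $zN_0z^{-1}\subset N_1$. The action of $z$ on the class of $v$ is induced by the operator $h_z=\sum_{u\in N_0/zN_0z^{-1}}uz$. The groups $I_1\cap z^{-j}I_1z^j$ decrease to $T_1N_0$, so one of them fixes $v$. For this $j$, the vector $h_z^jv$ is the trace of $z^jv$ from $z^jI_1z^{-j}\cap I_1$ to $I_1$, and is therefore fixed by $I_1$. Now
$$h_z^{j+1}v=\sum_{u\in N_0/N_1}uv',\qquad\textnormal{where } v'=\sum_{u\in N_1/zN_0z^{-1}}uz\,h_z^jv.$$
In the same way, $v'$ is a trace to the lower triangular pro-$p$-Iwahori subgroup, and is fixed by it. By Carter--Lusztig, the nonzero vector $h_z^{j+1}v$ generates $\sigma_\chi$ under $K$. The resulting map $C_\chi\to V$ has the required effect on $\Omega$, and it is injective by (2).
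\end{proof}

For $w$ in the Weyl group of $G_1$, let $N_w=N\cap w\overline Nw^{-1}$. Let $w\cdot\chi$ be the product of $w(\chi)$ with the inverses of the roots in $N_w$.

\begin{lemma}\label{lem:PS}
The map $\Omega(C_\chi)\to\Omega(\Pi_\chi)$ is an isomorphism. In case \eqref{caseA}, we have $\Omega^1(\Pi_\chi)=0$. In case \eqref{caseB}, the characters occurring in $\Omega^i(\Pi_\chi)$ are the $w\cdot\chi$ with $w$ of length $i$, and $\Omega^i(C_\chi)\to\Omega^i(\Pi_\chi)$ is surjective.
\end{lemma}

\begin{proof}
The Bruhat decomposition gives an increasing $B$-stable filtration of $\Pi_\chi$. Its graded pieces are the spaces $\cind_{N_w}^N(L)$, in order of increasing length of $w$, with $T$ acting on $L$ by the $w$-conjugate of $L_\chi$. By \eqref{shapiro}, such a piece has cohomology $L\otimes_k\nH^i_c(N_w,k)$. The piece $w=1$ contributes the line $\chi$ in degree $0$ and nothing else.

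In case \eqref{caseA}, the only other piece has $N_w=N\cong F$. Since $F\neq\bbQ_p$, every compact open subgroup $N'$ of $F$ lies in a subgroup $N''$ with $N''/N'\cong(\bbZ/p)^2$. Corestriction from $N'$ to $N''$ is zero in degree $0$. In degree $1$ it sends a homomorphism $\phi$ to $x\mapsto\phi(p^2x)=p\,\phi(px)=0$. So this piece contributes nothing in degrees $0$ and $1$.

In case \eqref{caseB}, the compact open subgroups of $N_w$ are Poincar\'e duality groups of dimension $\ell(w)$ \cite{La}. Corestriction is dual to restriction in the complementary degree. In positive degrees, restriction to a sufficiently small subgroup is zero. After conjugating by $\Lambda$, we see that $\nH^i_c(N_w,k)$ vanishes for $i\neq\ell(w)$. For $i=\ell(w)$ it is a line, on which $T_0$ acts by the product of the inverses of the roots in $N_w$. The group $\Lambda$ acts on $L\otimes_k\nH^{\ell(w)}_c(N_w,k)$ by a twist of the $w$-conjugate of the tautological character. Applying $L\otimes_R-$ therefore yields the line $w\cdot\chi$. All connecting maps of the filtration vanish for degree reasons, and the description of $\Omega^i(\Pi_\chi)$ follows.

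This space is finite-dimensional, so some $\Omega^i(r^{-1}C_\chi)$ surjects onto it. Multiplication by $r$ is an automorphism of $\Pi_\chi$, so $\Omega^i(C_\chi)$ surjects onto it as well. Finally, in both cases $\Omega(C_\chi)\to\Omega(\Pi_\chi)$ is an injection between lines.
\end{proof}

We write $\chi\rightsquigarrow Y$ if $Y$ embeds in $C_\chi/W$ for some \emph{nonzero} subrepresentation $W$. This relation has the following two properties.
\begin{itemize}[label=$\diamond$]
\item If $\chi\rightsquigarrow\bigoplus_iC_{\psi_i}$ and $\psi_i\rightsquigarrow Y_i$ for each $i$, then $\chi\rightsquigarrow\bigoplus_iY_i$.
\item If $Y$ is finitely generated and embeds in a quotient of $\Pi_\chi/C_\chi$, then $\chi\rightsquigarrow Y$. Indeed, $Y$ lies in the image of some $r^{-1}C_\chi\cong C_\chi$, and the kernel of this map is nonzero.
\end{itemize}
The next lemma turns composition factors of $\Omega(V)$ into direct summands.

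\begin{lemma}\label{lem:peel}
Let $V$ be a representation of $G_1$, and let $E\subset\Omega(V)$ be a finite-dimensional $T_0$-stable subspace.
\begin{enumerate}
\item If $\psi$ occurs in $E$, then $C_\psi$ embeds in a quotient of $V$.
\item Suppose $\chi_1$ and $\chi_2$ are two of the characters occurring in $E$, counted with multiplicity, and that $\chi_i\rightsquigarrow C_{\psi_i}$ for $i=1,2$. Then $C_{\psi_1}\oplus C_{\psi_2}$ embeds in a quotient of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\Omega(V)$ contains a direct sum $E\oplus E'$, and let $\chi\subset E$ be a stable line. Embed $C_\chi$ in $V$ as in Lemma \ref{lem:omega}(3), and let $W$ be any nonzero subrepresentation of $C_\chi$. By Lemma \ref{lem:omega}(2) we have $\Omega(W)=\Omega(C_\chi)=\chi$. Hence
$$\Omega(V/W)\ \supset\ (E/\chi)\oplus E'\oplus\Omega(C_\chi/W).$$
The sum is direct because $(E/\chi)\oplus E'$ injects into $\Omega(V/C_\chi)$, while $\Omega(C_\chi/W)$ maps to zero there.

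We apply this repeatedly along a composition series of $E$, starting with $E'=0$. For (1), take $W=C_\chi$ at each stage until the line $\psi$ is reached, and then use Lemma \ref{lem:omega}(3). For (2), take $W=C_\chi$ except at the stage $\chi_i$. At that stage choose $W$ with $C_{\psi_i}\subset C_{\chi_i}/W$, and add the line $\psi_i$ to $E'$. We end with a quotient $V'$ of $V$ such that $\psi_1\oplus\psi_2\subset\Omega(V')$. Parts (3) and (2) of Lemma \ref{lem:omega} give the embedding.
\end{proof}

\begin{propn}\label{prop:double}
There is a character $\chi$ such that $\chi\rightsquigarrow C_\chi\oplus C_\chi$.
\end{propn}

\begin{proof}
We treat the two cases separately.

\step{1} In case \eqref{caseA}, we show that $\dim\nH^1(N_0,\sigma_\chi)\geq2$ for every $\chi$. Suppose $F$ has characteristic $0$. Then $k[[N_0]]$ is a power series ring in $[F:\bbQ_p]\geq2$ variables, with maximal ideal $\mathfrak m$ say. Since $\sigma_\chi^{N_0}$ is a line, the dual of $\sigma_\chi$ is $k[[N_0]]/\mathfrak b$ for an $\mathfrak m$-primary ideal $\mathfrak b$. The space $\nH^1(N_0,\sigma_\chi)$ is dual to $\mathfrak b/\mathfrak m\mathfrak b$, which has dimension at least $2$ by Krull's theorem. If $F$ has characteristic $p$, then $N_0\cong k_F\times N_1$, and $\nH^1(N_0,\sigma_\chi)$ contains the infinite-dimensional space $\Hom(N_1,\sigma_\chi^{N_0})$.

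\step{2} We finish case \eqref{caseA}. By Lemma \ref{lem:PS} we have $\Omega(\Pi_\chi/C_\chi)\cong\Omega^1(C_\chi)$, and by Step 1 at least two characters occur in this space. Lemma \ref{lem:peel}(1) shows that the set
$$\Sigma(\chi):=\{\psi:\chi\rightsquigarrow C_\psi\}$$
is nonempty for every $\chi$. Lemma \ref{lem:peel}(2) then shows that every $\chi$ satisfies $\chi\rightsquigarrow C_{\psi_1}\oplus C_{\psi_2}$ for some $\psi_1,\psi_2$.

Among the finitely many sets $\Sigma(\chi)$ choose a minimal one, $\Sigma$. By transitivity, $\Sigma(\psi)=\Sigma$ for all $\psi\in\Sigma$. Take $\chi\in\Sigma$. The corresponding $\psi_1,\psi_2$ lie in $\Sigma$, so $\psi_i\rightsquigarrow C_\chi$. Hence $\chi\rightsquigarrow C_\chi\oplus C_\chi$.

\step{3} From now on we are in case \eqref{caseB}. Let $\alpha,\beta,\theta=\alpha\beta$ be the positive roots, viewed as characters of $T(\bbF_p)$, and put $\eta=\theta^{-1}$. We claim that $V:=\Pi_1/C_1$ satisfies
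$$\Omega^0(V)\cong\Omega^1(V)\cong\eta.$$
The Steinberg representation restricts to $B_0$ as $\Ind_{T_0N_1}^{B_0}(1)$, so $\nH^i(N_0,\sigma_1)=\nH^i(N_1,k)$. Commutators in $N_1$ are $p$-th powers, so the characters of $\nH^1(N_1,k)$ are $\alpha^{-1},\beta^{-1},\theta^{-1}$. By Poincar\'e duality, those of $\nH^2(N_1,k)$ are $(\beta\theta)^{-1},(\alpha\theta)^{-1},\theta^{-1}$. By Lemma \ref{lem:PS}, the space $\Omega^i(V)$ is the kernel of the surjection $\Omega^{i+1}(C_1)\to\Omega^{i+1}(\Pi_1)$. The characters of the target are $\alpha^{-1},\beta^{-1}$ for $i=0$, and $(\alpha\theta)^{-1},(\beta\theta)^{-1}$ for $i=1$. This proves the claim.

\step{4} We show that the three characters $\eta,\eta,1$ occur in $\Omega^1(C_\eta)$, and that $\eta\rightsquigarrow C_1$. If $p=2$, then $\eta=1$ and both statements follow from Step 3.

Suppose $p>2$, so that $\eta\neq1$. Both simple reflections $s$ satisfy $s\cdot\eta=\eta$. So the quotient $\Omega^1(\Pi_\eta)$ of $\Omega^1(C_\eta)$ has characters $\eta,\eta$. The highest weight of $\sigma_\eta$ is $(p-2)\rho$, where $\rho$ is half the sum of the positive roots. The dual Weyl module of this weight sits in an exact sequence
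$$0\longrightarrow\sigma_\eta\longrightarrow \nH^0((p-2)\rho)\longrightarrow1\longrightarrow0$$
(\cite[Prop. 3.18]{He1}). Multiplication by a highest weight vector of $\nH^0(\rho)$ embeds the middle term $N_0$-equivariantly in $\nH^0((p-1)\rho)=\sigma_1$. Its $N_0$-invariants therefore form a line. Hence the connecting map embeds the trivial character in $\nH^1(N_0,\sigma_\eta)$. This character lies in the kernel of $\Omega^1(C_\eta)\to\Omega^1(\Pi_\eta)$, which is $\Omega(\Pi_\eta/C_\eta)$. Thus $\eta\rightsquigarrow C_1$.

\step{5} We finish case \eqref{caseB}. By Step 3 there is an embedding $C_\eta\hookrightarrow V$. So $1\rightsquigarrow C_\eta$, and hence $1\rightsquigarrow C_1$ by Step 4. The finite-dimensional space $\Omega(V/C_\eta)$ surjects onto the kernel of $\Omega^1(C_\eta)\to\Omega^1(V)=\eta$. By Step 4, the two characters $\eta,1$ occur in this kernel. Applying Lemma \ref{lem:peel}(2) to $V/C_\eta$ gives $1\rightsquigarrow C_1\oplus C_1$.
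\end{proof}

We fix such a $\chi$ and write $\sigma=\sigma_\chi$ and $C=C_\chi$.

\begin{cor}\label{cor:letters}
For every $g\geq1$ there are a finitely generated subrepresentation $W\subset C$ and maps
$$w_0,\ldots,w_g:C\longrightarrow Q:=C/W$$
whose sum $C^{g+1}\to Q$ is injective. The projection $\pr:C\to Q$ satisfies $\Omega(\pr)=0$.
\end{cor}

\begin{proof}
Iterating Proposition \ref{prop:double} gives an embedding $C^{g+1}\hookrightarrow C/W$ with $W\neq0$. Lift the corresponding $K$-maps $\sigma\to C/W$ to linear maps $\sigma\to C$. By smoothness, the lifts are $K$-equivariant modulo a finite-dimensional subspace of $W$, which we may take to be nonzero. Replace $W$ by the subrepresentation which this subspace generates. The embedding lifts to the new quotient, and remains injective. Since $W\neq0$ we have $\Omega(W)=\Omega(C)$, so $\Omega(\pr)=0$.
\end{proof}

\section{Representations attached to algebras}

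Fix $g\geq1$ and the data of Corollary \ref{cor:letters}. Let $A=k\langle a_1,\ldots,a_g\rangle$ be the free algebra. For a vector space $E$ with endomorphisms $b_1,\ldots,b_g$, let $\Phi(E)$ be the quotient of $Q\otimes_kE$ by the relations
$$w_i(c)\otimes x=\pr(c)\otimes b_ix\qquad(c\in C,\ x\in E,\ 1\leq i\leq g).$$
This is a representation of $G_1$, functorial in $(E,b_1,\ldots,b_g)$.

\begin{lemma}\label{lem:onesided}
The map $w_0\otimes1:C\otimes_kE\to\Phi(E)$ is injective.
\end{lemma}

\begin{proof}
Consider the map $C^{g+1}\otimes_kE\to Q\otimes_kE$ with components $w_0\otimes1$ and $w_i\otimes1-\pr\otimes b_i$ for $1\leq i\leq g$. Since $\Omega(\pr)=0$, it has the same effect on $\Omega$ as the injective map $(w_0,\ldots,w_g)\otimes1$. It is therefore injective, by Lemma \ref{lem:omega}(2). So the image of $w_0\otimes1$ meets the relations trivially.
\end{proof}

The relations defining $\Phi(E)$ are indexed by $E$, and are usually infinite in number. The point of passing to $H=G_1\times G_1$ is that finitely many relations then imply all the others.

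Let $X$ be a representation of $H$. Inside $D:=\Hom_H(C\boxtimes C,X)$, consider the subspaces
$$D_1:=\Hom_H(Q\boxtimes C,X),\qquad D_2:=\Hom_H(C\boxtimes Q,X).$$
Their intersection is $\Hom_H(Q\boxtimes Q,X)$. For $1\leq i\leq g$, define linear maps $\opl_i:D_1\to D$ and $\opr_i:D_2\to D$ by
$$\opl_ix=x\circ(w_i\boxtimes1),\qquad \opr_ix=x\circ(1\boxtimes w_i).$$
They are functorial in $X$. For $x\in D_1\cap D_2$ we have
\begin{equation}\label{commute}
\opl_ix\in D_2,\qquad \opr_jx\in D_1,\qquad \opr_j\opl_ix=x\circ(w_i\boxtimes w_j)=\opl_i\opr_jx.
\end{equation}

Let $V$ be the quotient of $Q\boxtimes Q$ by the images of the $g$ maps $w_i\boxtimes\pr-\pr\boxtimes w_i$. It is finitely presented. By construction, $H$-maps $V\to X$ correspond to the elements $x\in D_1\cap D_2$ with $\opl_ix=\opr_ix$ for all $i$.

\begin{propn}\label{prop:twosided}
There is a linear map $\varepsilon:A\to\Hom_H(Q\boxtimes Q,V)$ such that $\varepsilon(1)$ is the projection and
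\begin{equation}\label{rules}
\opl_i\varepsilon(a)=\varepsilon(a_ia),\qquad \opr_i\varepsilon(a)=\varepsilon(aa_i)\qquad(a\in A).
\end{equation}
For a two-sided ideal $\fa\subset A$, put $S=A/\fa$, and let $V_\fa$ be the quotient of $V$ by the images of all $\varepsilon(a)$ with $a\in\fa$.
\begin{enumerate}
\item It suffices to divide by the images of the $\varepsilon(r)$, for $r$ in any set generating $\fa$ as a two-sided ideal.
\item The map $(C\boxtimes C)\otimes_kS\to V_\fa$ given by $y\otimes a\mapsto\varepsilon(a)\big((w_0\boxtimes w_0)y\big)$ is injective.
\item There is a unital homomorphism from the center of $S$ to $\End_H(V_\fa)$.
\end{enumerate}
\end{propn}

\begin{proof}
We first construct $\varepsilon$ and then verify the three assertions.

\step{1} We define $\varepsilon$ on words by induction on the length. Put $\varepsilon(a_i)=\opl_i\varepsilon(1)=\opr_i\varepsilon(1)$. This lies in $D_1\cap D_2$ by \eqref{commute}. Let $n\geq1$. Suppose that $\varepsilon$ is defined on words of length at most $n$, with values in $D_1\cap D_2$, and that \eqref{rules} holds for words $a$ of length less than $n$. Write a word of length $n+1$ as $a_iaa_j$. Then
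$$\opl_i\varepsilon(aa_j)=\opl_i\opr_j\varepsilon(a)=\opr_j\opl_i\varepsilon(a)=\opr_j\varepsilon(a_ia).$$
Define $\varepsilon(a_iaa_j)$ to be this element. By \eqref{commute}, the first expression lies in $D_2$ and the last lies in $D_1$. This completes the induction.

\step{2} In any quotient of $V$, the set of $a\in A$ for which $\varepsilon(a)$ becomes zero is a two-sided ideal, by \eqref{rules}. This proves (1).

\step{3} We prove (2). Form $\Phi(S)$ using left multiplication by the $a_i$. Right multiplication by the $a_i$ gives endomorphisms of $\Phi(S)$ which commute with $G_1$. Using these, form $X:=\Phi(\Phi(S))$. This is a representation of $H$, where the first factor of $H$ acts through the inner construction. It is a quotient of $(Q\boxtimes Q)\otimes_kS$.

For $s\in S$, let $x_s:Q\boxtimes Q\to X$ be the map $y\mapsto y\otimes s$. The defining relations say that $\opl_ix_s=x_{a_is}$ and $\opr_ix_s=x_{sa_i}$. So $x_1$ defines a map $V\to X$. This map carries $\varepsilon(a)$ to $x_a$, and therefore factors through $V_\fa$. Its composite with the map in (2) is
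$$(w_0\boxtimes w_0)\otimes1:(C\boxtimes C)\otimes_kS\longrightarrow X,$$
which is injective by two applications of Lemma \ref{lem:onesided}.

\step{4} We prove (3). Let $c\in A$ be central modulo $\fa$. In $V_\fa$ we have $\opl_i\varepsilon(c)=\opr_i\varepsilon(c)$, so there is a map $\varphi_c:V\to V_\fa$ with $\varphi_c\circ\varepsilon(1)=\varepsilon(c)$. Applying the $\opl_i$ gives $\varphi_c\circ\varepsilon(a)=\varepsilon(ac)$ for all $a\in A$. Hence $\varphi_c$ is an endomorphism of $V_\fa$, and $c\mapsto\varphi_c$ induces the required homomorphism.
\end{proof}

We now transport these representations to $G$, by an adjunction in the style of \cite{Em}. Let $U_0=U\cap\bG(\cO_F)$, let $M_m=M\cap K_m$, and put $J_m=K_mU_0$. Let $M^+$ be the monoid of all $y\in M$ with $yU_0y^{-1}\subset U_0$. Fix a central element $z\in M^+$ which strictly contracts $U$. For a representation $\pi$ of $G$, the monoid $M^+$ acts on $\pi^{U_0}$ by the operators $h_y=\sum_{u\in U_0/yU_0y^{-1}}uy$. Put
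$$\cJ(\pi):=\{x\in\pi^{U_0}:h_zx=x\}.$$
Every element of $M$ is moved into $M^+$ by a power of $z$. So the action of $M^+$ on $\cJ(\pi)$ extends uniquely to a smooth action of $M$.

\begin{lemma}\label{lem:adjoint}
We have $\cJ(\pi)^{M_m}\subset\pi^{J_m}$ for all $m\geq1$. The functor $\cJ$ has a left adjoint $\cI$, which preserves finite presentation. If $z$ acts trivially on a representation $X$ of $M$, then the unit $X\to\cJ(\cI(X))$ is injective.
\end{lemma}

\begin{proof}
The groups $J_m\cap z^{-j}J_mz^j$ decrease to $M_mU_0$, so one of them fixes a given $x\in\cJ(\pi)^{M_m}$. Then $x=h_z^jx$ is the trace of $z^jx$ from $z^jJ_mz^{-j}\cap J_m$ to $J_m$. This proves the first claim.

It follows that the functor $\pi\mapsto\Hom_M(k[M/M_m],\cJ(\pi))$ is represented by the quotient of $k[G/J_m]$ by the single relation $h_z[1]=[1]$. Every representation of $M$ is the cokernel of a map between direct sums of representations $k[M/M_m]$. The sums may be taken finite when the representation is finitely presented. Hence $\cI$ exists and preserves finite presentation.

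Finally, let $\overline P$ be opposite to $P$. For $x\in X$, let $f_x\in\Ind_{\overline P}^G(X)$ be the function supported on $\overline PU_0$ with constant value $x$ on $U_0$. Then $h_yf_x=f_{yx}$ for $y\in M^+$. So $x\mapsto f_x$ embeds $X$ in $\cJ(\Ind_{\overline P}^G(X))$, and this embedding factors through the unit.
\end{proof}

We write $\langle Y\rangle$ for the subrepresentation generated by a set of vectors $Y$.

\begin{thm}\label{mainthm}
For every $g\geq1$, there are a finitely presented representation $\pi$ of $G$, a generator $e\in\pi$, and a $k$-algebra homomorphism
$$\ell:A=k\langle a_1,\ldots,a_g\rangle\longrightarrow k[\bG(F_0)]$$
with the following properties. For a two-sided ideal $\fa\subset A$, put $S=A/\fa$ and $\pi_\fa:=\pi/\langle\ell(\fa)e\rangle$.
\begin{enumerate}
\item If $r_1,\ldots,r_n$ generate $\fa$ as a two-sided ideal, then $\pi_\fa=\pi/\langle\ell(r_1)e,\ldots,\ell(r_n)e\rangle$. In particular, $\pi_\fa$ is finitely presented whenever $S$ is.
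\item For $a\in A$, the vector $\ell(a)e$ is zero in $\pi_\fa$ if and only if $a\in\fa$.
\item If $S=0$, then $\pi_\fa=0$. Otherwise $\pi_\fa$ is not admissible.
\item There is a unital homomorphism from the center of $S$ to $\End_G(\pi_\fa)$.
\end{enumerate}
\end{thm}

\begin{proof}
Inflate $V$ and the $V_\fa$ to $M$, and put $\pi=\cI(V)$. It is finitely presented by Lemma \ref{lem:adjoint}.

\step{1} We define $e$ and $\ell$. Let $v\in\sigma\subset C$ be a nonzero vector and put $\overline v=\pr(v)$. For $a\in A$, set
$$u(a):=\varepsilon(a)(\overline v\boxtimes\overline v)\in V^{M_1}.$$
This vector generates the image of $\varepsilon(a)$. Since $\overline v$ generates $Q$, there are $\mu_i\in k[G_1]$ with $w_i(v)=\mu_i\overline v$. Letting $\mu_i$ act through the first factor of $H$, we obtain $u(a_ia)=\mu_iu(a)$ from \eqref{rules}.

Let $e(a)\in\pi$ be the image of $u(a)$ under the unit, and put $e=e(1)$. The vector $e$ generates $\pi$, and all the $e(a)$ are fixed by $J_1$. Lift $\mu_i$ to $k[M^+]$. Its action on $\cJ(\pi)$ is given by an element of $k[G]$. By density, this element agrees on $J_1$-fixed vectors with some $\ell_i\in k[\bG(F_0)]$. Define $\ell$ by $\ell(a_i)=\ell_i$. Then $e(a_ia)=\ell_ie(a)$, so $e(a)=\ell(a)e$ for all $a\in A$.

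\step{2} We verify the properties. Let $Y$ be any subset of $A$. By adjunction, $\cI$ takes the quotient of $V$ by the images of the $\varepsilon(a)$, $a\in Y$, to $\pi/\langle\ell(Y)e\rangle$. In particular $\cI(V_\fa)=\pi_\fa$. So (1) and (4) follow from parts (1) and (3) of Proposition \ref{prop:twosided}.

By Lemma \ref{lem:adjoint}, the space $V_\fa$ embeds in $\pi_\fa$, with $V_\fa^{M_1}$ landing in $\pi_\fa^{J_1}$. If $a\notin\fa$, then $\varepsilon(a)$ is nonzero in $V_\fa$ by Proposition \ref{prop:twosided}(2). Hence so is $u(a)$, which proves (2). If $S=0$, then $e=0$ in $\pi_\fa$. If $S\neq0$, then $V_\fa$ contains $C\boxtimes C$, whose space of $M_1$-invariants is infinite-dimensional. This proves (3).
\end{proof}

\section{An undecidability result}

We now choose particular algebras in Theorem \ref{mainthm}. The group $G$ is as in case \eqref{caseA} or \eqref{caseB}.

\begin{thm}\label{thm:undec}
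There is a finitely presented representation $\tau$ of $G$, with a generator $e$, such that no algorithm can answer any one of the following questions for all $x\in k[\bG(F_0)]$.
\begin{enumerate}
\item Is $xe=0$?
\item Is $\tau/\langle xe\rangle$ zero?
\item Is $\tau/\langle xe\rangle$ admissible?
\end{enumerate}
In particular, no algorithm can decide from a presentation whether a representation of $G$ is zero, whether it is admissible, or whether it is irreducible.
\end{thm}

\begin{proof}
By the theorem of Novikov and Boone \cite{Bo}, there is a finitely presented group $\Gamma$ with unsolvable word problem. Let $S_0=A/\fa_0$ be the finitely presented algebra obtained by freely adjoining two generators $b,c$ to $k[\Gamma]$. Put $\tau=\pi_{\fa_0}$.

Let $h$ be a word in the generators of $\Gamma$ and their inverses, viewed as an element of $A$. By Theorem \ref{mainthm}(2), we have $\ell(h-1)e=0$ in $\tau$ if and only if $h=1$ in $\Gamma$. The element $\ell(h-1)$ is computable from $h$, because $\ell$ is determined by finitely many fixed elements. So question (1) is undecidable.

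For the other questions we use a device in the style of \cite{Ra}. Let $S_h$ be the quotient of $S_0$ by the relation $r_h:=b(h-1)c-1$. If $h=1$ in $\Gamma$, then $S_h=0$. Otherwise $h-1$ has infinite rank on a direct sum $E$ of countably many copies of $k[\Gamma]$. Choose a linear map $c:E\to E$ such that $(h-1)c$ is injective, and let $b$ be a left inverse of $(h-1)c$. This makes $E$ an $S_h$-module, so $S_h\neq0$.

By parts (1) and (3) of Theorem \ref{mainthm}, the representation $\tau_h:=\tau/\langle\ell(r_h)e\rangle$ is zero if $h=1$ in $\Gamma$, and is non-admissible otherwise. So (2) and (3) are undecidable. A presentation of $\tau_h$ is obtained by adding one computable relation to a fixed presentation of $\tau$. Finally, the direct sum of $\tau_h$ and the trivial representation is irreducible if and only if $\tau_h=0$.
\end{proof}

\begin{thm}\label{thm:field}
There is a nonzero finitely presented representation $\tau$ of $G$ such that $\End_G(\tau)$ contains the rational function field $k(t)$.
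\end{thm}

\begin{proof}
By Theorem \ref{mainthm}, it suffices to find a nonzero finitely presented algebra $S$ whose center contains $k(t)$. Let $S$ be generated by a central invertible element $t$ and elements $x,x',y,y',b,c$. Writing $f=1-xx'$, we impose the relations
$$x'x=1,\qquad yx=txy,\qquad yf=f,\qquad y'(y-1)=1-f,\qquad bfc=1.$$

To see that $S\neq0$, let $E$ be the $k(t)$-vector space with basis $(v_{n,j})_{n,j\geq0}$. Let $x$ raise the index $n$ by one, and let $x'$ lower it by one, killing the $v_{0,j}$. Then $f$ is the projection onto the span $E_0$ of the $v_{0,j}$. Put $yv_{n,j}=t^nv_{n,j}$. Let $y'$ be zero on $E_0$ and inverse to $y-1$ on the span of the remaining basis vectors. Let $c$ be an isomorphism of $E$ onto $E_0$, and put $b=c^{-1}f$. All the relations hold.

In $S$ we have $fx=0$ and $yx^nf=t^nx^nf$. Hence, for $n\geq1$,
$$(t^n-1)\,y'x^nf=y'(y-1)x^nf=(1-f)x^nf=x^nf.$$
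Multiplying on the left by $b(x')^n$ and on the right by $c$ shows that the central element $t^n-1$ is invertible. Since $k$ is finite, every monic irreducible polynomial other than $t$ divides some $t^n-1$. So the center of $S$ contains $k(t)$.
\end{proof}

\begin{cor}\label{cor:functors}
Let $\tau$ be as in Theorem \ref{thm:field}. Then $\tau$ has no nonzero admissible quotient. Moreover, $\mathfrak A(\tau)=0$ for every additive functor $\mathfrak A$ from finitely presented representations of $G$ to either of the following categories:
\begin{enumerate}
\item finitely generated modules over the pro-$p$-Iwahori--Hecke algebra $\cH$;
\item $D^b_{\textnormal{coh}}(\cX)$, where $\cX$ is a noetherian formal algebraic stack whose underlying reduced stack is of finite type over $\bbF_p$.
\end{enumerate}
In particular, let $F$ be a finite extension of $\bbQ_p$ and $G=\GL_n(F)$, with $n\geq4$ if $F\neq\bbQ_p$ and $n\geq6$ if $F=\bbQ_p$. Then there is no faithful additive functor \eqref{EGH}.
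\end{cor}

\begin{proof}
The ring $\End_G(\tau)$ contains an infinite field, so it has no nonzero finite module. If $\tau'$ is admissible, then $\Hom_G(\tau,\tau')$ is finite, and is therefore zero.

Suppose $\mathfrak A(\tau)\neq0$. In (1), there is a maximal ideal $\mathfrak m$ of the center of $\cH$ such that $\mathfrak A(\tau)/\mathfrak m\,\mathfrak A(\tau)$ is nonzero, and this quotient is finite by \cite{Vi}. In (2), some cohomology sheaf of $\mathfrak A(\tau)$ has a nonzero fiber at a point of $\cX$ with values in a finite field, and this fiber is finite. In both cases we obtain a nonzero finite module over $\End_G(\tau)$, which is a contradiction. The stack $\cX_n$ satisfies the hypothesis of (2) by \cite{EG}.
\end{proof}

\begin{rmk}\label{rmk:limits}
Corollary \ref{cor:functors} concerns a functor defined on all finitely presented representations. It does not contradict the variant of \eqref{EGH} whose source consists only of finite complexes of compact inductions. It shows that some such restriction of the source is necessary.

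Our construction needs two commuting groups satisfying Proposition \ref{prop:double}. It therefore says nothing about groups of semisimple rank at most two with connected Dynkin diagram, such as $\GL_2(F)$ and $\GL_3(F)$, nor about $\GL_4(\bbQ_p)$ and $\GL_5(\bbQ_p)$. We do not know whether Theorem \ref{thm:undec} holds for $\GL_3(F)$ or for these last two groups.
\end{rmk}

\end{document}
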